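\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\hC}{\widehat C}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Sharp Novikov inequalities]
{Sharp Novikov inequalities for Lagrangian intersections in cotangent bundles}
\author{Claude}
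\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed manifold of dimension at least $9$ and let
$\xi\in H^1(M,\RR)$. We determine the least number of transverse
intersection points of the zero section of $T^*M$ with its image under a
symplectic isotopy of flux $\xi$. It equals the least rank of a complex
having the simple homotopy type of the Novikov complex. Nothing is assumed
about the fundamental group or about $\xi$.

As consequences, the Arnold conjecture for cotangent bundles, in its form
involving the Morse number, is false, and there are manifolds which do not
fiber over the circle although their zero section can be displaced.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Novikov inequalities and their sharpness}
Let $M$ be a closed connected manifold of dimension $n$ with fundamental
group $\pi$, and let $\xi\in H^1(M,\RR)$. A closed 1-form with
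non-degenerate zeros is called a \emph{Morse form}. Denote by $m(M,\xi)$ the
least number of zeros of a Morse form in the class $\xi$. S.~P.~Novikov
\cite{N} estimated this number from below by homological invariants.
M.~Braverman and M.~Farber \cite{BF} extended his inequalities to
non-isolated zeros and strengthened them by means of a flat bundle $\F$. For
Morse forms their theorem gives
\begin{equation}\label{E:BF}
 m(M,\xi)\ \ge\ \frac1{\dim\F}\sum_i\beta_i(\xi,\F),
\end{equation}
where $\beta_i(\xi,\F)$ are the twisted Novikov numbers.

The inequalities \eqref{E:BF} have a common source. The zeros of a Morse
form are a basis of the Novikov complex, whose simple homotopy type over the
Novikov completion of $\ZZ\pi$ depends only on $M$ and $\xi$. Let
$\mu(M,\xi)$ be the least rank of a complex of this simple homotopy type
(Definition~\ref{D:mu}). Then
\begin{equation}\label{E:univ}
 m(M,\xi)\ \ge\ \mu(M,\xi).
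\end{equation}
This is the strongest estimate which the simple homotopy type of the Novikov
complex can give.

Much of Novikov theory is concerned with the sharpness of \eqref{E:univ}. For
$n\ge6$ equality holds if $\pi=1$, by Smale's theorem, and if $\pi=\ZZ$ and
$\xi\ne0$, by Farber's theorem \cite{F}. By the work of F.~Latour \cite{Lt},
A.~Pajitnov \cite{P} and D.~Sch\"utz \cite{Sc}, it also holds for $n\ge6$
when $\xi\ne0$ satisfies a finiteness condition. For rational $\xi$ this
condition says that the kernel of $\xi:\pi\to\RR$ is finitely presented.
M.~Damian showed that equality can fail, both for $\xi\neq0$ \cite{D1} and
for $\xi=0$ \cite{D2}.

\subsection{Lagrangian intersections}
The graph $\Gamma(\alpha)\subset T^*M$ of a closed 1-form $\alpha$ is a
Lagrangian submanifold. It meets the zero section $0_M$ at the zeros of
$\alpha$. Fix $\alpha$ in the class $\xi$ and consider the submanifolds
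\[
 L=\phi\big(\Gamma(\alpha)\big),
\]
where $\phi$ is a compactly supported Hamiltonian diffeomorphism of $T^*M$.
These are the images of $0_M$ under symplectic isotopies of flux $\xi$. They
include the graphs of all closed forms in the class $\xi$. Let
$\ell(M,\xi)$ be the least number of points of $L\cap0_M$, taken over those
$L$ which are transverse to $0_M$. Clearly $\ell(M,\xi)\le m(M,\xi)$.

The \emph{Arnold conjecture} for cotangent bundles \cite{A}, in its strong
non-degenerate form, asserts that $\ell(M,0)$ equals the Morse number
$m(M,0)$. The homological lower bounds for $\ell(M,0)$ were proved by
H.~Hofer \cite{H} and by F.~Laudenbach and J.-C.~Sikorav \cite{LS}. The
method of generating functions gives the stable Morse number as a lower
bound; see \cite{EG,D2}. For $\xi\ne0$, Sikorav \cite{Si1} considered the
corresponding \emph{disjunction problem}: if $0_M$ can be displaced by a
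symplectic isotopy, must $M$ fiber over the circle? He obtained an
affirmative answer in some cases, among them $\pi=\ZZ$, $n\ge6$. Damian's
examples show that the lower bounds coming from generating functions cannot
settle either problem. They do not decide which side of \eqref{E:univ}
governs Lagrangian intersections.

\subsection{Formulation of the main result}
We prove that it is the algebraic side. Thus the Novikov inequalities become
sharp, for every fundamental group and every class, once graphs are replaced
by Lagrangian submanifolds isotopic to them.

\begin{Thm}\label{T:main}
Let $M$ be a closed connected manifold of dimension $n\ge9$. Then, for every
$\xi\in H^1(M,\RR)$,
\[
 \ell(M,\xi)\ =\ \mu(M,\xi).
\]
\end{Thm}

The inequality $\ell\ge\mu$ holds in all dimensions and follows from known
methods. The new part is the construction of a Lagrangian submanifold with
only $\mu(M,\xi)$ intersection points. The theorem shows in particular that
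$\ell(M,\xi)$ is a simple homotopy invariant of the pair $(M,\xi)$. We do
not know whether it remains true for $6\le n\le8$.

The case $\mu=0$ solves the disjunction problem in these dimensions.

\begin{Cor}\label{C:disj}
Let $n\ge9$. The zero section of $T^*M$ can be displaced from itself by a
symplectic isotopy of flux $\xi$ if and only if the Novikov complex of
$(M,\xi)$ is acyclic and its torsion in $\Wh(\pi,\xi)$ vanishes.
\end{Cor}

This is Latour's criterion \cite{Lt} for the existence of a closed 1-form
without zeros, with the finiteness condition deleted. If $\xi\neq0$ and the
criterion fails, then the least number of points of $L\cap0_M$, with no
transversality required, is one. Indeed, every non-zero class contains a
form with at most one zero \cite{FS}.

\begin{Cor}\label{C:sik}
For every $n\ge9$ there is a closed $n$-manifold $M$ which carries no closed
1-form without zeros, while $\ell(M,\xi)=0$ for all $\xi$ in an open dense
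subset of $H^1(M,\RR)$.
\end{Cor}

\subsection{The exact case}
For $\xi=0$, Theorem~\ref{T:main} is a statement about Hamiltonian isotopies
of the zero section. It gives the exact bound in Arnold's problem, and this
bound is in general smaller than the conjectured one.

\begin{Cor}\label{C:arn}
For every $n\ge9$ and every $c$ there are a closed $n$-manifold $M$ and a
compactly supported Hamiltonian diffeomorphism $\phi$ of $T^*M$, such that
$\phi(0_M)$ is transverse to $0_M$ and
\[
 \#\big(\phi(0_M)\cap0_M\big)\ \le\ m(M,0)-c .
\]
\end{Cor}

Conjugating by a contraction of the fibers, one can put the support of the
isotopy into any neighborhood of $0_M$. Hence the same conclusion holds for
every Lagrangian embedding of $M$ into any symplectic manifold.

\begin{Rem}
The Morse number bound for \emph{fixed points} of Hamiltonian
diffeomorphisms of closed symplectic manifolds was recently disproved in
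\cite{O}. That result is not used here. We know of no earlier counterexample
in a cotangent bundle.
\end{Rem}

\subsection{The method of the proof}
We first find a handle decomposition of $M$ in which all but $\mu(M,\xi)$ of
the handles cancel algebraically over the Novikov ring. On a cobordism whose
handles have indices between $3$ and $n-3$, we show that such an algebraic
cancellation can always be carried out by a closed 1-form. No finiteness
condition on $\xi$ is needed there. For $\xi=0$ this is classical; see
\cite{Sh}. The difference between $m$ and $\mu$ is therefore caused by the
handles of very low and very high index.

The low handles form a handlebody $W\times D^3$, on which the form may be
taken to be $\beta+q\cdot dq$. Here $\beta$ is a form on $W$ and $q\in D^3$.
Now the Morse index is not a symplectic invariant of a pair of Lagrangian
submanifolds. The shear
\[
 (q,p)\ \mapsto\ (q+2p,\,p)
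\]
fixes the zero section pointwise and takes the graph of $\beta-q\cdot dq$ to
the graph of $\beta+q\cdot dq$. The zeros of the first form have indices
larger by $3$, so they lie in the range where cancellation is possible. We
cancel them there and carry the result back by the shear. What comes back
need not be a graph, but it is Hamiltonian isotopic to one. The high handles
are treated in the same way.

\subsection{Contents}
In Section~\ref{S:alg} we define $\mu(M,\xi)$, bring chain complexes to a
normal form, and describe two families of examples.

In Section~\ref{S:cob} we cancel zeros of closed 1-forms on a cobordism.

In Section~\ref{S:lag} we treat the handles of low index by means of the
shear.

In Section~\ref{S:below} we prove the inequality $\ell\ge\mu$.

In Section~\ref{S:proof} we prove Theorem~\ref{T:main} and its corollaries.

\section{The number $\mu(M,\xi)$}\label{S:alg}

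\subsection{The Novikov ring}
We regard $\xi$ as a homomorphism $\pi\to\RR$. The \emph{Novikov ring}
$\Lambda=\Lambda_\xi$ consists of the formal sums $\lambda=\sum n_gg$,
$n_g\in\ZZ$, such that for each $c$ only finitely many $g$ satisfy
$n_g\ne0$ and $\xi(g)\ge c$. Put
\[
 \|\lambda\|=\max\{e^{\xi(g)}:\ n_g\neq0\},\qquad \|0\|=0 .
\]
The subring $\ZZ\pi$ is dense in $\Lambda$. An element is \emph{small} if
its norm is less than $1$, and a matrix is small if all its entries are. The
units $\pm g(1-a)$, with $g\in\pi$ and $a$ small, form a group. The quotient
of $K_1(\Lambda)$ by the image of this group is denoted by $\Wh(\pi,\xi)$.
For $\xi=0$ we have $\Lambda=\ZZ\pi$, the only small element is $0$, and
$\Wh(\pi,0)$ is the usual Whitehead group.

By a \emph{complex} we mean a finite chain complex of free left modules with
given finite bases. Its \emph{rank} is the total number of basis elements.
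A chain equivalence over $\Lambda$ is \emph{simple} if its torsion in
$\Wh(\pi,\xi)$ is zero. Let $C(M)$ be the complex over $\ZZ\pi$ defined by
a handle decomposition of $M$, and let
$\hC(M)=\Lambda\otimes_{\ZZ\pi}C(M)$. Up to simple equivalence it does not
depend on the decomposition \cite{M2}.

\begin{Def}\label{D:mu}
The number $\mu(M,\xi)$ is the least rank of a complex over $\Lambda$,
situated in arbitrary degrees, which is simply equivalent to $\hC(M)$.
\end{Def}

All our gradients are descending and have the standard form in Morse charts
near the zeros. A gradient is \emph{transverse} if its stable and unstable
manifolds meet transversally. We use the basic theorem of Novikov theory in
the following form; see \cite{Lt} and \cite[Appendix A]{Sc}.

\begin{Thm}\label{T:nov}
Let $\omega$ be a Morse form in the class $\xi$ on a closed connected
manifold $M$, with a transverse gradient. The Novikov complex $C(\omega)$,
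whose basis is the set of zeros graded by the index and whose differential
counts trajectories, is simply equivalent to $\hC(M)$.
\end{Thm}

This proves \eqref{E:univ}. The numbers $\beta_i(\xi,\F)$ are obtained from
any complex equivalent to $\hC(M)$ by a change of rings, so $\mu(M,\xi)$ is
at least the right hand side of \eqref{E:BF}.

\begin{Lem}\label{L:fold}
For $n\ge2$, the minimum in Definition~\ref{D:mu} is attained by a complex
situated in degrees $0,\dots,n$.
\end{Lem}

\begin{proof}
We use Whitehead's folding. Let $D$ be simply equivalent to $\hC(M)$ and
suppose that its lowest degree is $j<0$. Then $H_j(D)=0$, so
$\partial:D_{j+1}\to D_j$ has a section $s$. Add to $D$ the complex
$\mathrm{id}:D_j\to D_j$ placed in degrees $j+2$ and $j+1$. The elements
$(sx,x)$ of degree $j+1$, together with $D_j$ in degree $j$, form a
contractible subcomplex. The quotient by it is simply equivalent to $D$.
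It has the same rank as $D$, since the module $D_j$ has just been moved to
degree $j+2$. Repeating this, we remove all negative degrees. The same
operation on the dual complex removes the degrees above $n$.
\end{proof}

\subsection{Split complexes}
An \emph{elementary complex} is a direct sum of complexes of the form
$\mathrm{id}:R\to R$ in two adjacent degrees, where $R$ is the ground ring.
An \emph{elementary change of basis} over $\ZZ\pi$ is a composition of
operations $e_i\mapsto e_i+\lambda e_j$ and $e_i\mapsto\pm ge_i$, where
$i\ne j$, $\lambda\in\ZZ\pi$ and $g\in\pi$.

\begin{Def}\label{D:split}
A complex $C$ over $\ZZ\pi$ is \emph{$\xi$-split} if the basis of each $C_k$
is divided into three sets $A_k,R_k,B_k$, and bijections $A_k\to B_{k-1}$
are given, so that the following holds. For every $k$, the block of
$\partial_k$ going from $A_k$ to $B_{k-1}$ differs from the identity matrix
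by a small matrix. The number $\sum_k\#R_k$ is the \emph{residual rank}.
\end{Def}

No condition is imposed on the other blocks.

\begin{Lem}\label{L:split}
Let $C$ be a complex over $\ZZ\pi$ and $D$ a complex over $\Lambda$, both in
degrees $0,\dots,n$, where $n\geq1$. Suppose that $\Lambda\otimes C$ is
simply equivalent to $D$. Then there is an elementary complex $E$ in degrees
$0,\dots,n$ such that, after elementary changes of bases, $C\oplus E$ is
$\xi$-split with residual rank $\rk D$.
\end{Lem}

\begin{proof}
Let $f:\Lambda\otimes C\to D$ be a simple equivalence. Let $E$ be the sum,
over $1\le k\le n$, of the complexes $\mathrm{id}:D_k\to D_k$ in degrees $k$
and $k-1$. We use the same letter for an elementary complex over $\ZZ\pi$
and for its extension to $\Lambda$. Map $E$ to $D$ by the identity on the
upper copies of $D_k$ and by $\partial$ on the lower copies. Together with
$f$ this gives an equivalence $(\Lambda\otimes C)\oplus E\to D$. It is onto
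in positive degrees. It is also onto in degree $0$, because $f$ is onto on
$H_0$.

Its kernel $K$ is an acyclic complex of stably free modules in degrees
$0,\dots,n$. Hence $K$ is contractible and splits off as a complex.
Moreover, $K$ is a sum of complexes $\mathrm{id}:Z_k\to Z_k$ in degrees
$k+1$ and $k$, where $0\le k<n$ and the modules of cycles $Z_k$ are stably
free. After enlarging $E$ we may assume that the $Z_k$ are free. We obtain
an isomorphism of complexes
\[
 \Psi:\ (\Lambda\otimes C)\oplus E\ \longrightarrow\ D\oplus E',
\]
with $E'$ elementary, whose component from $\Lambda\otimes C$ to $D$ is
$f$. Therefore $\sum(-1)^k[\Psi_k]=0$ in $\Wh(\pi,\xi)$.

We are free to add the same elementary summands to $E$ and $E'$. We may also
change the basis in the part of $E'$ lying in degrees $k+1$ and $k$, by one
and the same invertible matrix in both degrees. Doing so for $k=0,\dots,n-1$
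in turn, we arrange that $[\Psi_k]=0$ for $k<n$. Then $[\Psi_n]=0$ as well.
After a further enlargement of $E$ and $E'$, this means that
\[
 \Psi_k=T_k\circ S_k,\qquad T_k=\diag(1-a_k,1,\dots,1).
\]
Here $a_k$ is small, and $S_k$ is a product of elementary matrices over
$\Lambda$ and of a diagonal matrix with entries $\pm g$.

Truncate the entries of these elementary matrices. This gives elementary
changes of bases $U_k$ over $\ZZ\pi$ for which $S_kU_k^{-1}$ is as close to
the identity as we wish. Let $\partial'$ be the differential of
$D\oplus E'$. In the new bases the differential of $C\oplus E$ is
\[
 U_{k-1}\,\partial\,U_k^{-1}
 =(S_{k-1}U_{k-1}^{-1})^{-1}\,\big(T_{k-1}^{-1}\partial'\,T_k\big)\,
  (S_kU_k^{-1}).
\]
So we may assume that it differs from $T_{k-1}^{-1}\partial'T_k$ by a small
matrix. Let $R_k$ correspond to the basis of $D_k$. Let $A_k$ and $B_k$
correspond to the upper and the lower generators of $E'$ in degree $k$. The
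block of $\partial'$ from $A_k$ to $B_{k-1}$ is the identity, and the $T_k$
are diagonal and differ from the identity by small matrices. This gives the
required splitting.
\end{proof}

\subsection{Some examples}\label{SS:ex}
Let $X$ be a finite connected 3-dimensional complex and let $n\ge9$. Embed
in $\RR^n$ a 3-dimensional polyhedron of the simple homotopy type of $X$.
Its regular neighborhood $N$ is a handlebody with handles of index at most
$3$. Let $M(X)$ be the double of $N$. It is obtained from $N$ by attaching
the dual handles, whose indices are at least $n-3\ge6$. Hence
$\pi_1M(X)=\pi_1X$, and $C(M(X))$ is simply equivalent to the direct sum of
$C(X)$ and its $n$-dual.

Both of the following examples are close to those of Damian \cite{D1,D2}.
We give the proofs in order to have them in every dimension $n\ge9$.

\begin{Prop}\label{P:BB}
For every $n\ge9$ there is a closed $n$-manifold $M$ which carries no closed
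1-form without zeros, and for which $\mu(M,\xi)=0$ on an open dense set of
classes $\xi$.
\end{Prop}

\begin{proof}
Let $P$ be a finite 2-dimensional flag complex which is acyclic but not
simply connected, for instance a flag triangulation of a spine of the
Poincar\'e sphere. Let $\pi$ be its right-angled Artin group and let $X$ be
the corresponding union of tori. The complex $C(X)$ has one generator
$e_\sigma$ for each simplex $\sigma$ of $P$, including the empty one, and
\[
 \partial e_\sigma=\sum_{v\in\sigma}\pm(v-1)\,e_{\sigma\setminus v}.
\]
Suppose that $\xi(v)\ne0$ for every vertex $v$. Then each $v-1$ is a unit of
the form $\pm g(1-a)$ with $a$ small. In the basis
$\prod_{v\in\sigma}(v-1)^{-1}e_\sigma$, the complex $\Lambda\otimes C(X)$
becomes the augmented simplicial chain complex of $P$, tensored with
$\Lambda$. So it is acyclic with zero torsion. The same is true for $-\xi$,
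and hence for the dual complex. Thus $\mu(M,\xi)=0$ for $M=M(X)$.

Suppose that $M$ has a closed 1-form without zeros. Perturb it so that its
class is rational and non-zero on every vertex. By \cite{T}, a multiple of
this class is induced by a fibration over the circle, so its kernel in $\pi$
is finitely presented. But a homomorphism $\pi\to\ZZ$ which is non-zero on
every vertex has finitely presented kernel only if $P$ is simply connected
\cite{BB,MMV}. This is a contradiction.
\end{proof}

\begin{Prop}\label{P:gap}
For every $n\ge9$ and $k\ge1$ there is a closed $n$-manifold $M$ with
$m(M,0)-\mu(M,0)\ge4k-8$.
\end{Prop}

\begin{proof}
Let $\pi=(\ZZ/2)^k*(\ZZ/3)^k$, with standard generators $a_1,\dots,a_k$ and
$b_1,\dots,b_k$. By Grushko's theorem $\pi$ needs $2k$ generators. Its
augmentation ideal $I$ needs fewer, as in \cite{GL}. Let $\Sigma_2$ and
$\Sigma_3$ be the sums of the elements of the two free factors. Let
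$J\subset I$ be the left ideal generated by the $k+2$ elements
\[
 2^k-\Sigma_2,\qquad 3^k-\Sigma_3,\qquad (a_j-1)+(b_j-1),\quad 1\le j\le k.
\]
Then $J$ contains $(a_j-1)(2^k-\Sigma_2)=2^k(a_j-1)$, and similarly
$3^k(b_j-1)$. So it contains $3^k(a_j-1)$, and therefore $a_j-1$ and
$b_j-1$. Thus $J=I$. Since $\pi$ is finitely presented, there is a complex
\[
 D:\qquad \ZZ\pi^{\,e}\to\ZZ\pi^{\,k+2}\to\ZZ\pi
\]
in degrees $2,1,0$ with $H_0(D)=\ZZ$ and $H_1(D)=0$.

We realize $D$ by a 3-complex, following Wall \cite{W2}. Let $Y$ be a finite
2-complex with fundamental group $\pi$, and let $\varphi:D\to C(Y)$ be a
chain map inducing the identity on $H_0$. By wedging $Y$ with 2-spheres we
can make $\varphi_2$ split injective. The cone of $\varphi$ then has
homology only in degree $2$. This homology is stably free and is a quotient
of $H_2(C(Y))=\pi_2(Y)$. Add more spheres to make it free of large rank, and
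attach 3-cells along lifts of a basis. For a suitable basis we get a complex
$X$ such that $D\to C(X)$ is a simple equivalence.

Let $M=M(X)$ and $\chi=1-(k+2)+e$. Then
\[
 \mu(M,0)\le2\rk D=2\chi+4k+8 .
\]
Now let a Morse function on $M$ have $c_i$ critical points of index $i$.
Then $c_1\ge2k$. The Morse inequalities over $\QQ$ give
$c_2-c_1+c_0\ge\chi$. Hence $c_0+c_1+c_2\ge\chi+4k$, and likewise
$c_n+c_{n-1}+c_{n-2}\ge\chi+4k$. So $m(M,0)\ge2\chi+8k$.
\end{proof}

\section{Closed 1-forms on a cobordism}\label{S:cob}

\subsection{Description of the data}\label{SS:data}
In this section $V$ is a compact connected $n$-manifold, possibly with
corners. We are given a Morse function $F:V\to[c_-,c_+]$ and a transverse
gradient $X$, which define a handle decomposition of $V$ relative to
$\partial_-V$. The boundary of $V$ consists of the regular levels
$\partial_\pm V=F^{-1}(c_\pm)$ and of a lateral part, which may be empty.
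The lateral part is a union of trajectories going from $\partial_+V$ to
$\partial_-V$.

We assume that \emph{all the indices lie between $3$ and $n-3$}. Then every
regular level is connected and has the same fundamental group $\pi$ as $V$.
Let $C(F)$ be the corresponding complex over $\ZZ\pi$. Its basis consists of
chosen lifts $\tilde x$ of the critical points to the universal covering,
with orientations of their unstable manifolds $W^u(\tilde x)$.

We need Morse's cancellation theorem in the local form given by Laudenbach
\cite{Ld}. Its hypotheses and conclusion involve only a neighborhood of the
compact set $K$ below.

\begin{Thm}\label{T:cancel}
Let $f$ be a Morse function with a gradient. Let $x,y$ be critical points
such that $W^u(x)$ and $W^s(y)$ meet transversally along exactly one
trajectory. Suppose that, for some $\eta>0$, all the other trajectories
issuing from $x$ cross the level $f(y)-\eta$. Let $K$ be the closure of
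$W^u(x)\cap\{f\ge f(y)-\eta\}$, and assume that it is compact. Then $f$ can
be changed in an arbitrarily small neighborhood of $K$ so that $x$ and $y$
disappear and no new critical points arise.
\end{Thm}

\begin{Prop}\label{P:cob}
Let $\alpha$ be a closed 1-form on $V$, with class $\xi$. Suppose that after
elementary changes of bases $C(F)$ is $\xi$-split with residual rank $d$.
Then for every sufficiently small $\eps>0$ there is a function $h$, with
compact support in $\Int V$, such that
\[
 dF+\eps\alpha+dh
\]
is a Morse form with exactly $d$ zeros.
\end{Prop}

\begin{proof}
We may change $F$ by a function with compact support in $\Int V$, and
$\alpha$ by the differential of such a function, since these changes can be
absorbed in $h$. An affine change of $F$ only rescales $\eps$, so we assume
that $[c_-,c_+]=[0,n]$.

\emph{Step 1: handle moves.} We use the operations from the proof of the
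$s$-cobordism theorem \cite{K,M1}; all of them take place in $\Int V$.
Handle slides, and changes of lifts and orientations, realize the elementary
changes of bases. So we may assume that $C(F)$ itself is $\xi$-split. We
regard $A_k,R_k,B_k$ as sets of critical points, and denote the bijection
$A_k\to B_{k-1}$ by $x\mapsto x'$.

Consider a level separating the indices $k-1$ and $k$, where
$4\le k\le n-3$. In it the attaching spheres have codimension $n-k\ge3$ and
the belt spheres have codimension $k-1\ge3$. Its fundamental group is $\pi$.
So the Whitney trick removes any two intersection points of a given pair of
spheres which carry the same element of $\pi$ and have opposite signs. After
all such pairs are removed, Definition~\ref{D:split} gives the following for
every $x\in A_k$.
\begin{itemize}
\item[$(*)$] There is exactly one trajectory $\gamma_x$ from $\tilde x$ to
$\tilde x'$. Any other trajectory from $\tilde x$ to a point $g\tilde y$,
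with $y\in B_{k-1}$ and $g\in\pi$, has $\xi(g)<0$.
\end{itemize}
No trajectory joins two critical points of the same index. We can therefore
rearrange the critical values, keeping $X$, so that
\[
 F=k\ \text{ on }A_k\cup R_k,\qquad F=k+\tfrac12\ \text{ on }B_k .
\]

\emph{Step 2: the perturbation by $\alpha$.} Let $a$ be a primitive of
$\alpha$ on the universal covering, so that $a(gz)=a(z)+\xi(g)$. Adding an
exact form to $\alpha$, we arrange that $a$ vanishes near the chosen lifts
of all the critical points. In particular $\alpha$ vanishes near the
critical points. Hence, for small $\eps$,
\begin{equation}\label{E:quarter}
 |\eps\alpha(X)|\le\tfrac14|dF(X)|\qquad\text{on }V .
\end{equation}
So $\omega=dF+\eps\alpha$ is a Morse form with the same zeros as $dF$, and
$X$ is a gradient for it. On the covering, $\omega$ has the primitive
$f=F+\eps a$.

Let $x\in A_k$. We compute the total decrease of $f$ along the trajectories
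issuing from $\tilde x$. Along $\gamma_x$ it is $\frac12$. Along any other
trajectory ending at $g\tilde y$ with $y\in B_{k-1}$ it is
$\frac12-\eps\xi(g)$, which exceeds $\frac12$ by $(*)$. There are only
finitely many trajectories of this kind. Along each remaining trajectory,
whether it ends at a critical point or on $\partial_-V$, the function $F$
decreases by at least $1$. By \eqref{E:quarter}, $f$ then decreases by at
least $\frac34$. Hence there is $\eta\in(0,\frac14)$ such that, for every
$k$ and every $x\in A_k$, all trajectories from $\tilde x$ other than
$\gamma_x$ cross the level $f(\tilde x')-\eta$.

\emph{Step 3: cancellation.} Let $K_x$ be the closure of
$W^u(\tilde x)\cap\{f\ge f(\tilde x')-\eta\}$. Along a trajectory issuing
from $\tilde x'$ the function $f$ decreases by at least $\frac34$. So, by
the usual compactness of broken trajectories, $K_x$ is a compact subset of
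the interior of the covering, and
\[
 K_x\subset W^u(\tilde x)\cup W^u(\tilde x').
\]
Unstable manifolds of distinct critical points are disjoint. Therefore the
sets $gK_x$, for all $g\in\pi$ and $x\in\bigcup_kA_k$, are pairwise
disjoint. It follows that the $K_x$ have neighborhoods which project
injectively onto disjoint open subsets of $\Int V$.

Apply Theorem~\ref{T:cancel} to $f$ in each of these neighborhoods. This
changes $\omega$ by the differential of a function with compact support in
$\Int V$. The zeros which remain are the $d$ points of $\bigcup_kR_k$.
\end{proof}

\section{Lagrangian submanifolds over a handlebody}\label{S:lag}

The aim of this section is the following substitute for
Proposition~\ref{P:cob} in low indices.

\begin{Prop}\label{P:low}
Let $N$ be a compact connected handlebody of dimension $n\ge9$ with handles
of index at most $3$. Let $\alpha$ be a closed 1-form on $N$, with class
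$\xi$. Suppose that after elementary changes of bases the complex $C(N)$
over $\ZZ\pi_1N$ is $\xi$-split with residual rank $d$. Then there are a
function $g$ on $N$ and a Hamiltonian isotopy with compact support in
$T^*(\Int N)$, with time-one map $\phi$, such that:
\begin{enumerate}
\item $\alpha+dg$ is positive on an outward vector field along $\partial N$;
\item $\phi(\Gamma(\alpha+dg))$ meets the zero section transversally in
exactly $d$ points.
\end{enumerate}
\end{Prop}

\subsection{A product structure}
The first lemma is a standard fact about thickenings; compare \cite{W1}.

\begin{Lem}\label{L:prod}
The handlebody $N$ is diffeomorphic to $W\times D^3$ with rounded corners,
where $W$ is a handlebody of dimension $n-3$ and the handles of $N$
correspond to the products of the handles of $W$ with $D^3$. In particular
$C(W)=C(N)$.
\end{Lem}

\begin{proof}
Put $r=n-3\ge6$. The assertion is clear for the 0-handles. Suppose that the
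union of the handles of index less than $k$ is $N'=W'\times D^3$, where
$1\le k\le3$. The space $\partial N'$ is obtained from
$\partial W'\times D^3$ by attaching cells of dimension at least
$r-3\ge3$. So the attaching spheres $S^{k-1}$ of the $k$-handles can be
homotoped into $\partial W'\times\{0\}$. Since $2(k-1)<r-1$, they can be
made embedded and disjoint there. Since $2(k-1)+2\le n-1$, the homotopy can
be replaced by an isotopy in $\partial N'$.

Along such a sphere, the three directions of $D^3$ form a 3-frame in the
framed normal bundle, which has rank $r-k+3$. This frame defines a map of
$S^{k-1}$ to the Stiefel manifold of 3-frames in $\RR^{r-k+3}$. That
manifold is $(r-k-1)$-connected, and $k-1\le r-k-1$. Hence the framing is
homotopic to the sum of a framing in $\partial W'$ and the standard framing
of $D^3$. Attaching $k$-handles to $W'$ with these framings completes the
induction step.
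\end{proof}

\subsection{The shear}
Let $q$ be the coordinate on $\RR^3$ and $p$ the dual coordinate. We write
$q\cdot dq$ for the differential of $|q|^2/2$, and $D^3_\rho$ for the ball
of radius $\rho$.

\begin{Lem}\label{L:shear}
Let $\beta$ be a closed 1-form on a compact manifold $W$ with boundary. Let
$h$ be a function with compact support in $\Int W\times\RR^3$, and suppose
that
\[
 \theta=\beta-q\cdot dq+dh
\]
is a Morse form. Then there is a Hamiltonian isotopy with compact support in
$T^*(\Int W\times\RR^3)$, with time-one map $\phi$, such that
$\phi(\Gamma(\beta+q\cdot dq))$ meets the zero section transversally,
exactly at the zeros of $\theta$.
\end{Lem}

\begin{proof}
Let $\sigma$ be the symplectomorphism of $T^*W\times T^*\RR^3$ which is the
identity on the first factor and is given on the second by
\[
 \sigma(q,p)=(q+2p,\,p).
\]
It fixes the zero section pointwise, and it takes the plane $p=-q$ to the
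plane $p=q$. For $0\le s\le1$ put
\[
 \Gamma_s=\Gamma(\beta-q\cdot dq+s\,dh),\qquad L_s=\sigma(\Gamma_s).
\]
Then $L_0=\Gamma(\beta+q\cdot dq)$. Also $L_1=\sigma(\Gamma(\theta))$ meets
the zero section transversally, exactly at the zeros of $\theta$.

Regard $h$ as a function on the cotangent bundle. With the appropriate sign
its Hamiltonian flow is the translation of the fibers by $s\,dh$, which
takes $\Gamma_0$ to $\Gamma_s$. So the flow of $H=\pm h\circ\sigma^{-1}$
takes $L_0$ to $L_s$. Let $K$ be the image under $\sigma$ of the union of
the parts of the $\Gamma_s$ lying over $\supp h$. It is a compact subset of
$T^*(\Int W\times\RR^3)$. A point of $L_0$ either stays in $K$ for
$0\le s\le1$, or has a neighborhood on which $H$ vanishes. Multiply $H$ by a
compactly supported function equal to $1$ near $K$. The flow of the product
still takes $L_0$ to $L_s$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:low}}
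Take $W$ from Lemma~\ref{L:prod}, and let $\alpha_W$ be a closed form on $W$
in the class corresponding to $\xi$. Let $f$ be a Morse function defining
the handle decomposition of $W$. Attach an open collar to $W$ to obtain a
manifold $W^+$. Extend $\alpha_W$ to a closed form on $W^+$, and extend $f$
to a proper function, bounded below, with no new critical points. Consider
\[
 F(w,q)=f(w)-|q|^2/2
\]
on $W^+\times\RR^3$, with the product gradient.

Choose $c_-<\min f$ and $c_+>\max_Wf$. The level $F=c_-$ is diffeomorphic to
$W^+\times S^2$. The unstable manifolds of the critical points meet it
inside $\Int W\times S^2$. Let $V$ be the closure of the union of the arcs
of trajectories in $\{c_-\le F\le c_+\}$ which end on the part
$W\times S^2$ of this level. Followed backwards, such a trajectory has
decreasing $|q|$, and so $f$ stays bounded on it. Thus $V$ is a compact
cobordism with $\partial_-V=W\times S^2$. Its lateral boundary consists of
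the trajectories ending on $\partial W\times S^2$.

The critical points of $F$ are those of $f$, with indices increased by $3$.
These indices lie between $3$ and $6\le n-3$, so $V$ is as in
Section~\ref{SS:data}, and $\pi_1V=\pi_1W$. All trajectories joining
critical points lie in $W\times\{0\}$. Hence $C(F)$ is $C(W)=C(N)$ shifted
by $3$.

Replace $W$ by a larger sublevel set of $f$, so that
$V\subset\Int W\times\RR^3$. This does not change $W$ up to diffeomorphism.
By Proposition~\ref{P:cob}, for small $\eps$ there is a function $h_0$,
supported in $\Int V$, such that
\[
 df+\eps\alpha_W-q\cdot dq+dh_0
\]
has exactly $d$ zeros in $V$, all non-degenerate. For small $\eps$ it has no
other zeros in $W\times\RR^3$. Indeed, outside $V$ a zero must have $q=0$,
and $df$ is bounded away from zero on $(W\times\{0\})\setminus V$. We also
take $\eps$ so small that $df+\eps\alpha_W$ is positive on an outward vector
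field along $\partial W$.

Divide this form by $\eps$ and substitute $\sqrt\eps\,q$ for $q$. We get a
Morse form $\beta-q\cdot dq+dh$ with $d$ zeros, where
$\beta=\alpha_W+df/\eps$ and $h$ has compact support in $\Int W\times\RR^3$.
Let $\phi$ be given by Lemma~\ref{L:shear}. Choose $\rho$ so large that the
support of the isotopy and the $d$ intersection points lie over
$W\times\Int D^3_{\rho/2}$.

Now identify $N$ with $W\times D^3_\rho$, rounding the corners near
$\partial W\times\partial D^3_\rho$. The form $\beta+q\cdot dq$ is positive
on an outward vector field along $\partial N$. It is cohomologous to
$\alpha$, so it equals $\alpha+dg$ for some $g$. The pair $g,\phi$ has the
required properties. \qed

\section{Estimate from below}\label{S:below}

The next proposition is obtained by the method of generating functions
\cite{LS,Si1,EG,D2}. We include a reduction to Theorem~\ref{T:nov}, because
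we need to keep track of the torsion for arbitrary $\xi$.

\begin{Prop}\label{P:below}
For every closed connected manifold $M$ and every $\xi$ we have
$\ell(M,\xi)\ge\mu(M,\xi)$.
\end{Prop}

\begin{proof}
Let $\alpha$ be a Morse form in the class $\xi$, and let
$L=\phi(\Gamma(\alpha))$ be transverse to $0_M$. The translate of $L$ by
$-\alpha$ is Hamiltonian isotopic to $0_M$. By Sikorav's theorem \cite{Si2}
it has a generating function $Q+h$ on some $M\times\RR^r$, where $Q$ is a
non-degenerate quadratic form on $\RR^r$ and $h$ has compact support. Thus
\[
 \omega=\alpha+dQ+dh
\]
is a Morse form whose zeros correspond bijectively to the points of
$L\cap0_M$. Their indices lie in $[0,n+r]$.

Add to $Q$ a non-degenerate form $Q'(v)$ in new variables, with $a'\ge n+2$
negative and $b'\ge a'+n+r+2$ positive squares. Multiply $h$ by
$\chi(v/\rho)$, where $\chi$ is a cut-off function equal to $1$ near the
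origin. For large $\rho$ this creates no new zeros, because $dQ'$ dominates
on the region where $\chi(v/\rho)$ is not constant. We keep the notation
$Q,h,\omega$. Let $a$ and $b$ be the numbers of negative and positive
squares of the new $Q$. The interval $I_1=[a',a'+n+r]$ contains the indices
of all zeros of $\omega$, and it contains $[a,a+n]$. The four intervals
\[
 I_0=[0,n],\qquad I_1,\qquad I_2=[b,b+n],\qquad I_3=[a+b,a+b+n]
\]
are at distance at least $2$ from one another.

Let $u$ be a Morse function on $Y=S^a\times S^b$ with four critical points
$y_0,y_1,y_2,y_3$, of indices $0,a,b,a+b$ and with distinct values. In a
Morse chart at $y_1$ we have $u=u(y_1)+Q$. Multiply $u$ by a large constant
and rescale the chart. Then the chart contains a closed ball $B$ with
$\supp h\subset M\times\Int B$, and the interval $u(B)$ contains no other
critical value. The form
\[
 \Omega=\alpha+du+dh
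\]
is a Morse form on the closed manifold $M\times Y$, whose fundamental group
is $\pi$. Its zeros are those of $\omega$, together with a copy of the zeros
of $\alpha$ over each $y_j$ with $j\ne1$.

Choose a transverse gradient of $\Omega$ with two properties. Near
$M\times\{y_j\}$, $j\neq1$, it is the product of a fixed transverse gradient
of $\alpha$ and a gradient of $u$. Outside these three submanifolds and
$M\times\Int B$, it strictly decreases $u$. A trajectory joining two zeros
over the same $y_j$, $j\ne1$, then stays in $M\times\{y_j\}$. Because of the
gaps between the four intervals, we get
\[
 C(\Omega)=C(\alpha)\oplus C'\oplus C(\alpha)[b]\oplus C(\alpha)[a+b].
\]
Here $[i]$ raises degrees by $i$, and $C'$ is a complex in the degrees $I_1$
whose rank is $\#(L\cap0_M)$.

Apply Theorem~\ref{T:nov} to $M\times Y$ and to $M$. It gives a simple
equivalence from $C(\Omega)$ to
\[
 C(\alpha)\oplus C(\alpha)[a]\oplus C(\alpha)[b]\oplus C(\alpha)[a+b].
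\]
For reasons of degree it is a direct sum of four equivalences
$f_0,\dots,f_3$. Up to shifts, $f_0,f_2,f_3$ are self-equivalences of
$C(\alpha)$, and $f_1$ maps $C'$ to $C(\alpha)$. The four torsions, taken
with suitable signs, add up to zero. So, composing $f_1$ with $f_0,f_2,f_3$
or with their homotopy inverses, we obtain a simple equivalence from
$C'[-a]$ to $C(\alpha)$. Therefore $\#(L\cap0_M)=\rk C'\ge\mu(M,\xi)$.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

In view of Proposition~\ref{P:below}, we have to construct a submanifold $L$
with $\mu=\mu(M,\xi)$ transverse intersection points. Fix a closed form
$\alpha$ in the class $\xi$.

\subsection{A decomposition of $M$}
By Lemma~\ref{L:fold} there is a complex $D$ of rank $\mu$, in degrees
$0,\dots,n$, which is simply equivalent to $\hC(M)$. Apply
Lemma~\ref{L:split} to $C(M)$ and $D$. The birth of a cancelling pair of
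handles adds an elementary summand to $C(M)$, up to an elementary change of
bases. So $M$ has a handle decomposition whose complex becomes $\xi$-split,
with residual rank $\mu$, after elementary changes of bases $U_0,\dots,U_n$.

The levels of the decomposition lying between the indices $2$ and $n-2$ are
connected and have fundamental group $\pi$. Hence $U_3$ and $U_{n-3}$ can be
realized by handle slides and by changes of lifts and orientations. After
this, the sets $A_k,R_k,B_k$ for $k=3$ and $k=n-3$ consist of actual
handles. Among the 3-handles, attach those of $A_3$ first. Among the
$(n-3)$-handles, attach those of $B_{n-3}$ last. We get a decomposition
\[
 M=N_-\cup V\cup N_+ .
\]
The handlebody $N_-$ consists of all the handles of index at most $2$ and
the handles of $A_3$. The piece $N_+$ consists of the handles of $B_{n-3}$
and all the handles of index at least $n-2$. The cobordism $V$ consists of
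the remaining handles, whose indices lie between $3$ and $n-3$. All three
pieces are connected and have fundamental group $\pi$.

For every $k$ the sets $A_k$ and $B_{k-1}$ belong to the complex of the same
piece. The changes $U_k$ with $k\ne3,n-3$ each act within one piece. So the
complexes of the three pieces become $\xi$-split after elementary changes of
bases. Their residual ranks $d_-,d_0,d_+$ satisfy
\[
 d_-+d_0+d_+=\mu .
\]

\subsection{The three pieces}
Apply Proposition~\ref{P:low} to $N_-$ and $\alpha$. We obtain a function
$g_-$ and a Hamiltonian diffeomorphism $\phi_-$ giving $d_-$ transverse
intersection points. The form $\alpha+dg_-$ is positive on a vector field
pointing out of $N_-$.

Apply Proposition~\ref{P:cob} to $V$, and put $g_0=(F+h)/\eps$. Then
$\alpha+dg_0$ is a Morse form with $d_0$ zeros. For small $\eps$ it is
positive on a vector field pointing into $V$ along $\partial N_-$ and out of
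$V$ along $\partial N_+$.

Turned upside down, $N_+$ is a handlebody with handles of index at most $3$.
Its incidence matrices are obtained by transposing the original ones and
replacing each $g\in\pi$ by $\pm g^{-1}$. This operation preserves
elementary changes of bases. It takes a $\xi$-split complex to a
$(-\xi)$-split one, with the roles of the $A$'s and $B$'s exchanged. So
Proposition~\ref{P:low} applies to $N_+$ and $-\alpha$. Multiply the result
by $-1$ in the fibers of $T^*N_+$. We obtain $g_+$ and $\phi_+$ such that
$\phi_+(\Gamma(\alpha+dg_+))$ has $d_+$ transverse intersection points with
the zero section. The form $\alpha+dg_+$ is positive on a vector field
pointing into $N_+$.

\subsection{Gluing}
Shrink the three pieces slightly before making these choices, so that they
are separated by two collars $\partial N_\pm\times[0,1]$. Let $t$ be the
collar coordinate, increasing from $N_-$ towards $N_+$. Choose the product
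structures so that $\partial_t$ agrees at both ends of each collar with the
transverse vector fields just described. Extend $g_-,g_0,g_+$ a little way
into the collars.

We want a function $g$ on each collar which agrees with the given functions
near its ends and satisfies
\[
 \partial_tg+\alpha(\partial_t)>0 .
\]
This inequality already holds near the ends. It can be fulfilled on the
whole collar as soon as the function at the upper end exceeds the function
at the lower end by a sufficiently large amount. We achieve this by adding a
large constant to $g_0$ and a still larger constant to $g_+$. The three
forms are not affected.

In this way we obtain a function $g$ on $M$ such that $\alpha+dg$ restricts
to the three given forms and has no zeros in the collars. Extend $\phi_\pm$
by the identity to $T^*M$, and put
\[
 L=\phi_-\phi_+\big(\Gamma(\alpha+dg)\big).
\]
The graph $\Gamma(\alpha+dg)$ is Hamiltonian isotopic to $\Gamma(\alpha)$,
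and hence so is $L$. The intersection $L\cap0_M$ is transverse. It has $d_-$
points over $N_-$, $d_0$ points over $V$, $d_+$ points over $N_+$, and no
others. Therefore $\ell(M,\xi)\le\mu$, and Theorem~\ref{T:main} is proved.
\qed

\subsection{Proofs of the corollaries}
We have $\mu(M,\xi)=0$ exactly when $\hC(M)$ is acyclic with zero torsion.
This gives Corollary~\ref{C:disj}. Corollaries~\ref{C:sik} and~\ref{C:arn}
follow by applying Theorem~\ref{T:main} to the manifolds of
Propositions~\ref{P:BB} and~\ref{P:gap}, respectively. \qed

\end{document}
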